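\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\dbar{\bar\partial}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\Hom{{\rm Hom\,}}
\def\Ob{\overline\Omega}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Proper maps from finite type domains into balls]
{Proper holomorphic maps from finite type domains in $\C^3$ into balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32H35, 32T25, 32T40}

\begin{document}

\begin{abstract}
We prove that every smoothly bounded pseudoconvex domain of finite type in
$\C^3$ admits a proper holomorphic map into the unit ball of $\C^4$, and a
proper embedding into a ball that is continuous up to the boundary. This
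answers a question of Forstneri\v c in the only dimension where it was still
open. We obtain corresponding results for semiregular domains of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\{\rho<0\}$ be a bounded pseudoconvex domain in $\C^n$, $n\ge2$,
with $C^\infty$ boundary $M$, and let $\B_N$ be the unit ball in $\C^N$. If
$\Omega$ is strictly pseudoconvex, then it embeds properly into $\B_N$ for
large $N$, by theorems of L\o w, \cite{Low}, and Forstneri\v c, \cite{F1}.
Dor, \cite{Dor}, and Hakim, \cite{Hak}, constructed proper maps in
codimension one. For weakly pseudoconvex domains some hypothesis is needed,
since Sibony, \cite{Sib}, found a smoothly bounded domain of infinite type in
$\C^2$ with no proper map into any bounded convex domain. On the other hand,
Noell and Stens\o nes, \cite{NS}, proved the following:

\smallskip
{\it If $n=2$ and $M$ is real analytic, then there is a proper holomorphic
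map $\Omega\to\B_3$ that is continuous on $\Ob$.}
\smallskip

In 1993 Forstneri\v c, \cite{F2}, p.~337, asked whether every bounded
pseudoconvex domain in $\C^n$ with real analytic boundary maps properly into
some ball. Recently Edigarian, \cite{Ed}, gave counterexamples for each
$n\ge4$. He also showed that finite type boundary points in $\C^3$ are peak
points, and he pointed out that this does not by itself give a proper map.
Our main result settles the remaining case.

\begin{thm}\label{main}
Let $\Omega\subset\C^3$ be a smoothly bounded pseudoconvex domain of finite
D'Angelo type.

\smallskip\noindent
(i) There is a proper holomorphic map $\Omega\to\B_4$.

\smallskip\noindent
(ii) There are a proper holomorphic map $\Omega\to\B_5$ and a proper
holomorphic embedding $\Omega\to\B_8$, both continuous on $\Ob$.
\end{thm}

Compact real analytic boundaries are of finite type, \cite{DF1}, \cite{DA}.
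Thus the answer to Forstneri\v c's question is affirmative precisely when
$n\le3$. The target dimension in (i) is optimal, see Example~\ref{sharp}.
We do not know whether the map in (i) can be chosen continuous on $\Ob$.

\smallskip
Given positive integers $m=(m_1,\ldots,m_N)$ and $Z\in\C^N$, we write
$$
t\cdot Z=(t^{1/m_1}Z_1,\ldots,t^{1/m_N}Z_N),\qquad
\sigma(Z)=\sum_i|Z_i|^{m_i},
$$
and we call a function $B$ {\it homogeneous} if $B(t\cdot Z)=tB(Z)$ for
$t>0$. We say that $p\in M$ is {\it semiregular} if there are local
coordinates $(z,w)\in\C^{n-1}\times\C$ centered at $p$, and a tuple $m$, such
that
\begin{equation}\label{semireg}
\rho=\Re w+P(z)+o\big(|w|+\sigma(z)\big),
\end{equation}
where $P$ is a homogeneous polynomial, and $P>B$ outside the origin for some
continuous homogeneous plurisubharmonic function $B$. This is the bumping
description of the semiregular, or h-extendible, points of Diederich and
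Herbort, \cite{DH}, and Yu, \cite{Yu}. They include finite type points in
$\C^2$, on convex domains, and of Levi corank one.

Let $A(\Omega)$ be the algebra of holomorphic functions that are continuous
on $\Ob$. Theorem~\ref{main} is a consequence of the following approximation
theorem.

\begin{thm}\label{approx}
Assume either that $n=3$ and $\Omega$ is of finite type, or that all points
of $M$ are semiregular. Let $L\subset\Omega$ be compact and let $\epsilon>0$.

\smallskip\noindent
(i) If $F_0\in A(\Omega)^{n+1}$ and $|F_0|<1$ on $M$, then there is a proper
holomorphic map $F\colon\Omega\to\B_{n+1}$ with $|F-F_0|<\epsilon$ on $L$.

\smallskip\noindent
(ii) If $\varphi$ is continuous on $M$, $F_0\in A(\Omega)^{n+2}$, and
$|F_0|<\varphi$ on $M$, then there is $F\in A(\Omega)^{n+2}$ with
$|F|=\varphi$ on $M$ and $|F-F_0|<\epsilon$ on $L$.
\end{thm}

Such maps are built by adding up a large number of peaking functions, so one
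must control how these overlap. At semiregular points there are natural
polydiscs that do this. At a general finite type point in $\C^3$ we only have
such control in the direction transverse to the complex tangent space. The
next result shows that this is enough. By a {\it transverse curve} we mean a
smooth one-dimensional submanifold of $M$ that is nowhere complex tangential.

\begin{thm}\label{curves}
If $n=3$ and $\Omega$ is of finite type, then the points of $M$ that are not
semiregular lie on a countable union of transverse curves.
\end{thm}

\begin{remark}
The method of increasing the modulus of a map by almost orthogonal increments
is that of \cite{Low} and \cite{F1}. In our situation the constants are not
uniform over $M$, and we keep the target dimension independent of them by
choosing the increments with the Lov\'asz local lemma. Along the transverse
curves we rely on the finite comparison theorem of \cite{Ed}, stated as
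Theorem~\ref{edig} below. Theorem~\ref{curves} and the semiregular case of
Theorem~\ref{approx} do not depend on \cite{Ed}.
\end{remark}

\section{The setup}\label{setup}

We begin with the property of boundary sets that drives the construction.

\begin{df}
A compact set $K\subset M$ is {\it good} if there is $c_K\in(0,1]$ with the
following property. For any $N\ge n$, any continuous maps
$f\colon\Ob\to\Hom(\C^N,\C^{N-n})$ and $\chi\colon\Ob\to[0,\infty)$, and any
$\epsilon>0$, there is $G\in A(\Omega)^N$ such that
\begin{equation}\label{good}
|G|\le\chi+\epsilon\ \text{ and }\ |fG|\le\epsilon\ \text{ on }\Ob,\qquad
|G|\ge c_K\chi-\epsilon\ \text{ on }K.
\end{equation}
\end{df}

The next two propositions are proved in Section~\ref{goodsec}.

\begin{prop}\label{propA}
The set of semiregular points is contained in a countable union of good sets.
\end{prop}

\begin{prop}\label{propB}
If $n=3$ and $\Omega$ is of finite type, then each transverse curve is
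contained in a countable union of good sets.
\end{prop}

Our peaking functions will come from homogeneous models. By a {\it model} we
mean a triple $(m,B,c)$, where $B$ is a continuous homogeneous
plurisubharmonic function on some $\C^N$ and $c>0$. For each $m$ we fix a
countable set of such functions $B$ that is dense for uniform convergence on
$\{\sigma=1\}$. A model is {\it standard} if $B$ belongs to this set and $c$
is rational. Thus there are countably many standard models. The following
lemma is a variant of the constructions of peak functions on bumped models in
\cite{BF}, \cite{DH}, and \cite{Yu}.

\begin{lma}\label{model}
For each model there are $\epsilon_0>0$ and a holomorphic function $H$ on
$$
\{(W,Z);\ \Re W+B(Z)+c\sigma(Z)<\epsilon_0(1+|W|)\}
$$
such that $H(0,0)=1$ and $|H|\le C(1+|W|+\sigma(Z))^{-1}$.
\end{lma}

\begin{proof}
By Theorem~4.4.4 in \cite{Ho} there is an entire function $g$ with $g(0)=1$
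and $\int|g|^2e^{-2B}(1+|Z|^2)^{-3N}<\infty$. By continuity and homogeneity,
the maximum of $B$ on the unit ball centered at $Z$ is $B(Z)+o(\sigma(Z))$
as $Z\to\infty$. Hence $|g|\le C\exp(B+c\sigma/4)$.

Choose $\theta_0>0$ so that $\cos\theta\ge3/4$ and
$B(e^{i\theta}\cdot Z)\le B(Z)\cos\theta+c\sigma(Z)/4$ for
$|\theta|\le\theta_0$, using principal branches, and consider
$$
H_\theta(W,Z)=\int_{\arg\tau=\theta}e^{\tau(W-1)}g(\tau\cdot Z)\,d\tau .
$$
Put $s=\epsilon_0(1+|W|)-\Re W-B-c\sigma$, so that our set is $\{s>0\}$.
There the integrand is bounded by $Ce^{|\tau|\ell}$, where
$$
\ell=\epsilon_0(1+|W|)-\tfrac34(1+s)-\tfrac c4\sigma-\sin\theta\ \Im W .
$$
If $\epsilon_0\le1/2$, then $1+|W|\le C(1+s+\sigma+|\Im W|)$ with $C$
independent of $\epsilon_0$. For small $\epsilon_0$ we therefore have
$\ell\le-c'(1+|W|+\sigma)$, $c'>0$, when $\theta=\pm\theta_0$ and
$\pm\Im W\ge0$, and also when $\Im W=0$ and $|\theta|\le\theta_0$. By
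Cauchy's theorem all $H_\theta$ agree near $\{\Im W=0\}$. Thus $H_{\theta_0}$
and $H_{-\theta_0}$ patch together to the desired function.
\end{proof}

We fix $\epsilon_0$ and $H$ for each model. By a {\it multivalued map} to
$\C^N$ we mean a holomorphic map $Z=\{Z^1,\ldots,Z^d\}$ to a symmetric power
of $\C^N$. The latter is an affine algebraic variety, with the coefficients
of the polynomial $\prod_i(t-\sum_j\lambda_jZ_j^i)$ in $(t,\lambda)$ as
coordinates. Let $U(p,r)$ be the ball with center $p$ and radius $r$.

\begin{df}
A {\it support} at $p\in M$, with model $(m,B,c)$, radius $r$, and exponent
$A$, consists of a holomorphic function $W_p$ and a multivalued map $Z_p$ on
$U(p,r)$, all of whose values vanish at $p$, such that
\begin{gather}
\Re W_p+B(Z_p^i)+c\sigma(Z_p^i)\le\rho+\epsilon_0|W_p|,\label{s1}\\
|W_p(\zeta)|+\sigma(Z^i_p(\zeta))\ge|\zeta-p|^A\label{s2}
\end{gather}
for all $i$. A set $E\subset M$ is {\it uniformly supported} if each
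$p\in E$ is given a support, all with the same model, $r$, and $A$, and the
diameter of $E$ is at most $r/8$.
\end{df}

Given a support we put
$$
g_p=|W_p|+\min_i\sigma(Z_p^i),\qquad
D_p(t)=\{\zeta\in U(p,r);\ g_p(\zeta)\le t\}.
$$
Let $\delta>0$, let $\Omega_\delta=\{\rho<\epsilon_0\delta\}$, and let $k$ be
a positive integer. In view of \eqref{s1}, the function
\begin{equation}\label{hdef}
h_p=\frac1d\sum_{i=1}^dH\big(W_p/\delta,\ \delta^{-1}\cdot Z_p^i\big)^k
\end{equation}
is defined on $U(p,r)\cap\Omega_\delta$. It is symmetric in the $Z_p^i$ and
hence holomorphic. Moreover,
\begin{equation}\label{hest}
h_p(p)=1,\qquad|h_p|\le C(1+g_p/\delta)^{-k},
\end{equation}
where $C$ depends only on $k$ and the model.

\section{Proofs of Theorems~\ref{main}, \ref{approx}, and \ref{curves}}

We first prove Theorem~\ref{curves}. The point is that along a complex
tangential curve the model polynomial is generically independent of one real
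variable. Such polynomials can be analyzed by one-variable methods.

\begin{lma}\label{poly}
Let $l\ge2$ be an integer and let $\mu>0$ be rational. Let $P(y,z)$ be a real
polynomial in $y,z,\bar z$ such that $P(t^{1/l}y,t^{1/\mu}z)=tP(y,z)$ for
$t>0$, and assume that $P$ is plurisubharmonic in $(z_1,z)\in\C^2$, where
$z_1=x+iy$. Assume also that $P$ contains the monomial $y^l$ and at least one
other monomial, but none of the monomials $z^k$ and $y^{l-1}z^k$, $k\ge1$.
Then there is a continuous plurisubharmonic function $B(z_1,z)$ with the same
homogeneity such that $B<P$ outside the origin, and $\mu$ is an integer.
\end{lma}

\begin{proof}
Since $P$ is convex in $y$, $l$ is even and we may assume that the
coefficient of $y^l$ is $1$. The minimum $\psi(z)=\min_yP(y,z)$ is attained
at a unique point $y=\gamma(z)$. By Kiselman's minimum principle,
\cite{Ki}, $\psi$ is subharmonic. The functions $\psi$ and $\gamma$ are
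continuous, semialgebraic, and positively homogeneous of degrees $\mu$ and
$\mu/l$. In particular they are real analytic outside finitely many rays.

\smallskip\noindent
{\bf Claim:} $\psi$ is not harmonic in any open sector.
\smallskip

Suppose that it is, and let $u=y-\gamma(z)$. Over a smaller sector we have
$P-\psi=u^jQ$, where $j$ is even, $2\le j\le l$, $\gamma$ and $Q$ are real
analytic, and $Q>0$ on $\{u=0\}$. The Levi form of $u^jQ$, applied to the
vector $(v,1)$ in the kernel of $\partial u$, is
$$
-ju^{j-1}Q\gamma_{z\bar z}+O(u^j).
$$
This is nonnegative for both signs of $u$, so $\gamma$ is harmonic. Thus
$\gamma=\Im(bz^{\mu/l})$ and $\psi=\Re(b'z^\mu)$ in the sector. The function
$$
\tilde P(y,\tau)=P\big(y+\Im(be^{\mu\tau/l}),e^\tau\big)-\Re(b'e^{\mu\tau})
$$
is plurisubharmonic on $\C^2$, and it is a monic polynomial in $y$ with real
analytic coefficients. By analytic continuation its lowest order term is
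$y^jh(\tau)$, where $h$ is positive somewhere. Rescaling $y$ we see that
$y^jh$ is plurisubharmonic, and so
\begin{equation}\label{det}
(j-1)h\Delta h\ge j|\nabla h|^2 .
\end{equation}
Now $h=e^{\lambda\Re\tau}h_0(\Im\tau)$, where $\lambda=\mu(1-j/l)$ and $h_0$
is periodic, since $\mu$ is rational. At a maximum point of $h_0$,
\eqref{det} gives $(j-1)\lambda^2\ge j\lambda^2$. Hence $j=l$, that is,
$$
P=\big(y-\Im(bz^{\mu/l})\big)^l+\Re(b'z^\mu).
$$
The coefficients of $y^{l-1}$ and $y^0$ in $P$ are polynomials without
harmonic terms. It follows first that $b=0$ and then that $b'=0$. Thus
$P=y^l$, contrary to the hypothesis, and the claim is proved.

\smallskip
By the claim we can divide the circle into arcs shorter than $\pi/\mu$ so
that $\psi$ is smooth and strictly subharmonic near the rays through the
endpoints. On each arc let $\alpha(\theta)>0$ be the solution to
$\alpha''+\mu^2\alpha=0$ that is $1$ at both ends, and then smooth $\alpha$
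near the endpoints, keeping it positive. For small $\epsilon>0$,
$B_0=\psi-\epsilon|z|^\mu\alpha(\arg z)$ is subharmonic. By homogeneity
$P-B_0\ge c(y^l+|z|^\mu)$ for some $c>0$. Since $\Re z_1^l>0$ near
$z_1=\pm1$, we can take $B=B_0-\epsilon'\Re z_1^l$ with $\epsilon'>0$ small.
Finally, $P(0,z)>B_0(z)$ for $z\ne0$, so the polynomial $P(0,z)$ is nonzero by
the maximum principle, and $\mu$ is its degree.
\end{proof}

Let $u$ be a smooth function on a manifold $S$. At a zero of finite order,
some derivative of $\Re u$ or $\Im u$ vanishes and has nonzero differential.
Therefore, outside a countable union of smooth hypersurfaces of $S$, $u$ is
flat at each of its zeros.

\begin{lma}\label{generic}
Assume that $n=3$ and $\Omega$ is of finite type. Let $X$ be a nonvanishing
smooth vector field on a smooth submanifold $S$ of $M$. Outside a countable
union of smooth hypersurfaces of $S$, every point where $X$ is complex
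tangential is semiregular.
\end{lma}

\begin{proof}
It is enough to work near a point where $X$ is complex tangential. Choose
coordinates $(x,s)$ on $S$ with $X=\partial/\partial x$, let
$\iota\colon S\to\C^3$ be the inclusion, and identify $X$ with
$\partial_x\iota$. Choose smooth maps $V,\nu\colon S\to\C^3$ such that
$\partial\rho\cdot V=0$, $\partial\rho\cdot\nu=1/2$, and $X,V,\nu$ are
linearly independent over $\C$. For a smooth function $f$ on $S$ we form the
series $\tilde f=\sum_j(iy)^j\partial_x^jf/j!$. Given smooth maps
$f_k\colon S\to\C^3$, we get formal power series
$$
\Phi=\tilde\iota+\sum_{k\ge1}\tilde f_kz^k,\qquad
\rho\circ\Phi=\sum a_{j\alpha\beta}\,y^jz^\alpha\bar z^\beta,
$$
with smooth coefficients on $S$. If we keep $s$ fixed and expand these
coefficients in $x$ at a point $p$, then $\Phi$ becomes a formal holomorphic
map $\Phi^p$ of the variables $z_1=x-x(p)+iy$ and $z$. The functions
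$c_j=a_{j00}$ do not depend on the $f_k$. We have $c_0=0$, and $c_1$ vanishes
where $X$ is complex tangential.

For each $l\ge2$ we now choose the $f_k$ on the open set $\{c_l\ne0\}$ so
that
\begin{equation}\label{normal}
a_{0k0}=a_{l-1,k,0}=0,\quad k\ge1,
\end{equation}
at all points where $c_0,\ldots,c_{l-1}$ are flat. Start with $f_1=V$ and
$f_k=0$ for $k\ge2$. Adding $f$ to $f_k$ does not affect the terms with
$\alpha+\beta<k$, and it adds $\partial\rho(\tilde\iota)\cdot\tilde f$ to
$\sum_ja_{jk0}y^j$. If $f=b'\nu$, the constant term of this series is $b'/2$.
If $f=bX$, the series is
$$
\tfrac12\tilde b\,(\partial_x-i\partial_y)\sum_jc_jy^j,
$$
which equals $-\frac i2lc_lb\,y^{l-1}+O(y^l)$ at the points in question. So
for $k=1,2,\ldots$ we can first choose $b'$ and then $b$, both smooth on
$\{c_l\neq0\}$, to achieve \eqref{normal}. For $k=1$ we get $b'=0$, so
$X,f_1,\nu$ are still independent.

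As $l$ varies we have produced countably many smooth functions
$a_{j\alpha\beta}$. After removing countably many hypersurfaces, each of
them, and each $c_j$, is flat at all of its zeros. Let $p$ be a remaining
point where $X$ is complex tangential. By finite type,
$\rho\circ\Phi^p(z_1,0)$ is not identically zero. Hence there is a first $l$
with $c_l(p)\ne0$, and $l\ge2$. We use the $f_k$ that belong to this $l$.
Since $\rho\circ\Phi^p(0,z)$ is not identically zero either, we can define
$$
\mu=\min\Big\{\frac{\alpha+\beta}{1-j/l};\ j<l,\
a_{j\alpha\beta}(p)\ne0\Big\}>0.
$$
Give $z_1$ the weight $1/l$ and $z$ the weight $1/\mu$. The coefficients that
vanish at $p$ are flat there and do not contribute to $\rho\circ\Phi^p$. So
this series has no terms of weight less than $1$, and its part of weight $1$
is a polynomial $P(y,z)$ that does not involve $x$. It contains $y^l$ and
some other monomial, and by \eqref{normal} it contains no $z^k$ or
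$y^{l-1}z^k$.

Truncate $\Phi^p$ at a high order and use
$(z_1,z,w)\mapsto\Phi^p(z_1,z)+w\nu(p)$ as a chart. Then
$$
\rho=\Re w+P(y,z)+o\big(|w|+|z_1|^l+|z|^\mu\big).
$$
The weighted dilations of $\rho$ converge to $\Re w+P$ in $C^2$ on compact
sets, so $P$ is plurisubharmonic. By Lemma~\ref{poly}, $p$ is semiregular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
We show by induction on $\dim S$ that the points of a smooth submanifold
$S\subset M$ that are not semiregular lie on countably many transverse
curves. This is clear if $\dim S=0$. Otherwise let $S'$ be the set of points
where $TS$ is contained in the complex tangent space of $M$. The assertion
for the points of $S'$ follows from Lemma~\ref{generic}, applied to local
coordinate vector fields, and the induction hypothesis. If $\dim S=1$, then
$S\setminus S'$ is a transverse curve. If $\dim S\ge2$, then $S\setminus S'$
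locally carries nonvanishing complex tangential vector fields, and we
conclude as before.
\end{proof}

By Theorem~\ref{curves} and Propositions~\ref{propA} and \ref{propB}, either
hypothesis in Theorem~\ref{approx} implies that $M$ is a countable union of
good sets. Nothing else is used in the rest of this section.

\begin{lma}\label{push}
Assume that $M$ is a countable union of good sets. Let $N\ge n+1$, let
$f\colon\Ob\to\Hom(\C^N,\C^{N-n-1})$ and $\varphi\colon M\to(0,\infty)$ be
continuous, and let $F\in A(\Omega)^N$ satisfy $|F|<\varphi$ on $M$. For each
compact $L\subset\Omega$ and $\epsilon>0$ there is $F'\in A(\Omega)^N$ such
that
\begin{gather*}
0<\varphi^2-|F'|^2<\epsilon\ \text{ on }M,\qquad
|F'-F|<\epsilon\ \text{ on }L,\\
|F'|^2>|F|^2-\epsilon\ \text{ and }\ |f(F'-F)|<\epsilon\ \text{ on }\Ob.
\end{gather*}
\end{lma}

\begin{proof}
Let $K_0,K_1,\ldots$ be good sets that cover $M$, each repeated infinitely
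often, and choose $\epsilon_j>0$ with $\sum\epsilon_j<\epsilon$. Put $F_0=F$,
and assume that $F_j$ is constructed with $\gamma_j=\varphi^2-|F_j|^2>0$ on
$M$. Take $\chi$ equal to $\sqrt{\gamma_j}/2$ on $M$ and to $0$ on $L$. Apply
\eqref{good} on $K_j$ with the $N-n$ linear forms
$(f,\langle\,\cdot\,,F_j\rangle)$, and let $F_{j+1}=F_j+G$. If the error in
\eqref{good} is small enough, then $|G|<\epsilon_j$ on $L$, we have
$|fG|<\epsilon_j$ and $|F_{j+1}|^2>|F_j|^2-\epsilon_j$ on $\Ob$, and
$$
0<\gamma_{j+1}\le\gamma_j+\epsilon_j\ \text{ on }M,\qquad
\gamma_{j+1}\le(1-c_{K_j}^2/4)\gamma_j+\epsilon_j\ \text{ on }K_j.
$$
The continuous functions $\gamma_j+\sum_{i\ge j}\epsilon_i$ decrease. Their
limit is zero at each point of $M$, because each good set recurs. By Dini's
theorem the convergence is uniform, so we can take $F'=F_j$ for a large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
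For (i) we may assume that $L$ is nonempty and $|F_0|+\epsilon<1$. Choose
$\epsilon_j>0$ with $\sum_{j\ge0}\epsilon_j<\epsilon$ and put $L_0=L$. Given
$F_j$ and $L_j$, obtain $F_{j+1}$ from Lemma~\ref{push} with $N=n+1$,
$\varphi=1$, $L_j$, and $\epsilon_j$. Then choose a compact set
$L_{j+1}\supset L_j$ in $\Omega$ so that $1-|F_{j+1}|^2<\epsilon_j$ outside
$L_{j+1}$, in such a way that the interiors of the $L_j$ exhaust $\Omega$.
The $F_j$ converge locally uniformly to a holomorphic map $F$ with $|F|\le1$
and $|F-F_0|<\epsilon$ on $L$. By the maximum principle $F$ maps into
$\B_{n+1}$. It is proper, since $|F|^2\ge1-\sum_{i\ge j}\epsilon_i$ outside
$L_{j+1}$.

For (ii), assume that $\gamma_j=\varphi^2-|F_j|^2>0$ on $M$. Apply
Lemma~\ref{push} to the zero map, with $N=n+2$,
$f=\langle\,\cdot\,,F_j\rangle$, and $\sqrt{\gamma_j/2}$ in place of
$\varphi$. If the error is small enough, the resulting map $G_j$ satisfies
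$|G_j|<\epsilon_j$ on $L$, and $F_{j+1}=F_j+G_j$ satisfies
$\gamma_j/4<\gamma_{j+1}<3\gamma_j/4$. Since $|G_j|^2<\gamma_j$ on $M$, the
series $\sum G_j$ converges uniformly on $\Ob$, and $F=\lim F_j$ is as
required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The maps into $\B_4$ and $\B_5$ are obtained from Theorem~\ref{approx} with
$F_0=0$, $\varphi=1$, $\epsilon=1$, and $L$ a point. For the embedding, take
$t>0$ small and $\varphi=(1-t^2|\zeta|^2)^{1/2}$ in part (ii) of that
theorem, and use the map $\zeta\mapsto(t\zeta,F(\zeta))$.
\end{proof}

\section{Construction of good sets}\label{goodsec}

We first show that a uniformly supported set is good as soon as the sets
$D_p(t)$ have polynomially bounded overlap. We use the local lemma of
Erd\H os and Lov\'asz, see \cite{AS}, Chapter~5, in the following form:

\smallskip
{\it If finitely many events have probability at most $a$, each is mutually
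independent of all but at most $b$ of the others, and $ea(b+1)\le1$, then
with positive probability none of them occurs.}
\smallskip

We also use Kohn's theorem, \cite{Ko}, which together with the Sobolev lemma
says that a $\dbar$-closed $(0,1)$-form $\alpha$, smooth on $\Ob$, is
$\dbar u$ for some $u\in C(\Ob)$ with
$\sup|u|\le C\|\alpha\|_{C^{n+1}(\Ob)}$.

\begin{prop}\label{crit}
Let $E\subset M$ be uniformly supported and let $\kappa\ge1$. For $p\in E$
and small $\delta>0$, let $\Psi_{p,\delta}\colon\B_n\to\C^n$ be holomorphic
maps with $\Psi_{p,\delta}(0)=p$, whose images shrink to $p$ as $\delta\to0$,
uniformly in $p$. Assume that the functions
$\delta^{-1}\rho\circ\Psi_{p,\delta}$ are uniformly bounded in $C^2$, with
gradients at $0$ uniformly bounded from below. Assume further that for each
$s\in(0,1)$ there is $C$ such that for all small $\delta$ there is a set
$J\subset E$ with the following properties:

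\smallskip\noindent
(a) $J$ has at most $C\delta^{-\kappa}$ points, and the sets
$Q_p=\Psi_{p,\delta}(\{|\xi|\le s\})$, $p\in J$, cover $E$.

\smallskip\noindent
(b) For $p\in J$ and $R\ge1$, there are at most $CR^\kappa$ points $q\in J$
such that $D_q(R\delta)$ meets $D_p(R\delta)$.

\smallskip\noindent
Then $\overline E$ is good.
\end{prop}

\begin{proof}
Fix $p_0\in E$ and an integer $k\ge5\kappa+n+2$, and let $U=U(p_0,r/2)$. All
the functions $h_p$ in \eqref{hdef}, $p\in E$, are holomorphic on
$U\cap\Omega_\delta$. Since $|\rho\circ\Psi_{p,\delta}|\le C\delta|\xi|$, the
map $\Psi_{p,\delta}$ takes a fixed ball into $U\cap\Omega_\delta$ when
$\delta$ is small. By \eqref{hest} and the Cauchy estimates we can fix $s$ so
small that this ball contains $\{|\xi|\le2s\}$ and
\begin{equation}\label{half}
|h_p|\ge1/2\quad\text{on }Q_p.
\end{equation}
We may also assume that $\Psi_{p,\delta}^{-1}(M)\cap\{|\xi|\le s\}$ lies in a
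graph with uniformly bounded Lipschitz constant. Let $J$ be as in the
hypothesis. Below, $C$ and $C_1$ denote constants that are independent of
$\delta$, of $N$ and $f$ in \eqref{good}, and of the number $\eta$ to be
chosen.

By (b), a given point belongs to at most $CR^\kappa$ of the sets
$D_p(R\delta)$, $p\in J$. Summing \eqref{hest} dyadically we get
\begin{equation}\label{sums}
\sum_{p\in J}|h_p(\zeta)|\le C_1,\qquad
\sum_{p\in J,\ g_p(\zeta)>R\delta}|h_p(\zeta)|\le C_1R^{\kappa-k}
\end{equation}
for $\zeta\in U\cap\Omega_\delta$ and $R\ge1$.

Let $N$, $f$, and $\chi$ be given. For each $p\in J$ choose an
$n$-dimensional subspace of the kernel of $f(p)$, and let $v_p$ be uniformly
distributed in its unit ball, independently for different $p$. Put
$$
S=\sum_{p\in J}h_pv_p.
$$

\noindent
{\bf Claim:} There is $\eta>0$, independent of $\delta$, $N$, and $f$, such
that $|S|\ge\eta$ on $\overline E$ with positive probability.
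\smallskip

Let $\eta<1/2$ be small and define $R$ by $C_1R^{\kappa-k}=\eta$. For
$q\in J$ let $J_q$ be the set of $p\in J$ such that $D_p(R\delta)$ meets
$D_q(R\delta)$, and let $S_q=\sum_{p\in J_q}h_pv_p$. From \eqref{half} and
\eqref{sums} we first see that $Q_q\subset D_q(R\delta)$, and then that
$|S-S_q|\le\eta$ on $Q_q$. Let $\mathcal A_q$ be the event that
$|S_q|\le2\eta$ at some point of $Q_q\cap M$. The $Q_q$ are compact and so
cover $\overline E$. Thus it is enough to avoid all the $\mathcal A_q$.

The map $S_q\circ\Psi_{q,\delta}$ is holomorphic and bounded by $C_1$ for
$|\xi|\le2s$, and hence uniformly Lipschitz for $|\xi|\le s$. The set
$\Psi_{q,\delta}^{-1}(M)\cap\{|\xi|\le s\}$ has an $\eta$-dense subset with
at most $C\eta^{1-2n}$ points, and $\mathcal A_q$ implies that
$|S_q\circ\Psi_{q,\delta}|\le C\eta$ at one of them. If all $v_p$ except
$v_q$ are fixed, then by \eqref{half} this inequality at a given point
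confines $v_q$ to a ball of radius $2C\eta$ in a space of real dimension
$2n$. So the probability of $\mathcal A_q$ is at most
$C\eta^{1-2n}\eta^{2n}=C\eta$.

The event $\mathcal A_q$ depends only on the $v_p$ with $p\in J_q$. By (b),
$J_q$ meets $J_{q'}$ for at most $CR^{2\kappa}$ points $q'$, and
$R^{2\kappa}\le C\eta^{-1/2}$ since $k-\kappa\ge4\kappa$. For small $\eta$
the local lemma applies, and the claim follows.

\smallskip
Fix such vectors $v_p$ and let
$$
G_0=C_1^{-1}\sum_{p\in J}\chi(p)h_pv_p .
$$
By \eqref{s2}, \eqref{hest}, and (a), for each fixed $t>0$ we have
\begin{equation}\label{far}
\sum_{p\in J,\ |p-\zeta|\ge t}|h_p(\zeta)|=O(\delta^{k-\kappa}),\qquad
\zeta\in U\cap\Omega_\delta .
\end{equation}
Since $\chi$ and $f$ are uniformly continuous and $f(p)v_p=0$, it follows
from \eqref{sums} and \eqref{far} that $G_0-\chi S/C_1$ and $fG_0$ tend to
zero uniformly on $U\cap\Ob$ as $\delta\to0$.

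Let $\vartheta$ be a cutoff function in $U$, $0\le\vartheta\le1$, that is $1$
on $U(p_0,r/4)$. The set $\Omega_\delta$ contains a neighborhood of $\Ob$ of
width comparable to $\delta$. By \eqref{far} and the Cauchy estimates, the
form $\dbar(\vartheta G_0)=G_0\dbar\vartheta$ is therefore
$O(\delta^{k-\kappa-n-1})$ in $C^{n+1}(\Ob)$. Kohn's theorem gives
$u\in C(\Ob)^N$ with $\dbar u=\dbar(\vartheta G_0)$ and
$\sup|u|=O(\delta)$. For small $\delta$, $G=\vartheta G_0-u$ satisfies
\eqref{good} with $K=\overline E$ and $c_K=\eta/C_1$.
\end{proof}

At semiregular points condition (b) comes from an engulfing property of the
kind proved by Catlin, \cite{Ca}, in $\C^2$.

\begin{proof}[Proof of Proposition~\ref{propA}]
At a semiregular point $p$, let $\Phi_p=(z,w)$ be the coordinates in
\eqref{semireg}, and choose a standard model with $B+2c\sigma\le P$. Then
$W_p=w$ and $Z_p=z$ form a support with a small radius and exponent
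$\bar m+1$, where $\bar m=\max m_i$. Hence the set of semiregular points is a
countable union of uniformly supported sets $E$ such that the maps $\Phi_p$,
$p\in E$, are uniformly bi-Lipschitz on $U(p,r)$. We show that each such $E$
satisfies the hypotheses of Proposition~\ref{crit}.

Let $\Delta_t(z,w)=(t\cdot z,tw)$ and
$\Psi_{p,t}=\Phi_p^{-1}\circ\Delta_t$. The derivatives of
$\rho\circ\Phi_p^{-1}$ are uniformly bounded near $0$, and by
\eqref{semireg} its Taylor series has no terms of weight less than $1$. So on
any fixed ball the functions $t^{-1}\rho\circ\Psi_{p,t}$ are uniformly
bounded in $C^2$ for small $t$. Their derivative with respect to $\Re w$ at
$0$ is $1$. The volume of $D_p(t)$ is comparable to $t^\kappa$ for small $t$,
where $\kappa=2+\sum2/m_i$.

\smallskip\noindent
{\bf Claim:} There are $t_0>0$ and $C_2$ such that if $p,q\in E$, $t\le t_0$,
and $D_q(t)$ meets $D_p(t)$, then $D_q(t)\subset D_p(C_2t)$.
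\smallskip

At a common point we have $|\rho|\le Ct$. Moving inward a fixed multiple of
$t$ we find $\zeta$ with $\rho(\zeta)\le-t$ and
$g_p(\zeta)+g_q(\zeta)\le Ct$. Then $\xi=\Psi_{q,t}^{-1}(\zeta)$ stays in a
bounded set, and $\Psi_{q,t}$ maps a ball of fixed radius centered at $\xi$
into $\Omega\cap U(p,r)$. Let $h$ be the function $h_p$ in \eqref{hdef} with
$k=1$ and $\delta=\Lambda t$. If $\Lambda$ is a large constant, then
$|h(\zeta)|\ge1/2$, since $H(0,0)=1$. As $h$ is uniformly bounded,
$|h\circ\Psi_{q,t}|\ge1/4$ on a smaller ball of fixed radius centered at
$\xi$. By \eqref{hest} we have $g_p\circ\Psi_{q,t}\le Ct$ there, which means
that
$$
\Theta=\Delta_t^{-1}\circ(\Phi_p\circ\Phi_q^{-1})\circ\Delta_t
$$
is uniformly bounded on this ball. Replacing $\Phi_p\circ\Phi_q^{-1}$ by its
Taylor polynomial of degree $\bar m$ at $0$ changes $\Theta$ by
$O(t^{1/\bar m})$ on bounded sets. Since all norms on the polynomials of
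degree at most $\bar m$ are equivalent, $\Theta$ is uniformly bounded on
$\{|w|+\sigma(z)\le1\}$. This proves the claim.

\smallskip
Given $s$, choose $c_1\in(0,1)$ so that $D_p(C_2c_1\delta)\subset Q_p$, and
let $J\subset E$ be maximal such that the sets $D_p(c_1\delta)$, $p\in J$,
are disjoint. Then (a) follows from the volume estimate and the claim. If
$R\delta\le t_0$, then the disjoint sets $D_q(c_1\delta)$, for the points $q$
counted in (b), lie in $D_p(C_2R\delta)$, and we get (b) by comparing
volumes. If $R\delta>t_0$, then (b) follows from (a).
\end{proof}

At the other boundary points in $\C^3$ we obtain supports from Theorem~2.2 in
\cite{Ed}, of which we need the following part.

\begin{thm}[Edigarian]\label{edig}
Let $\rho$ define a smooth pseudoconvex hypersurface germ of finite type at
$0\in\C^3$. There are local holomorphic coordinates $(z,w)$ in which
$$
\rho=\Re w+a(z)+O(|w||z|+|w|^2),\qquad a(z)=O(|z|^2),
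$$
a finite surjective holomorphic map $\pi$ from a reduced irreducible complex
space $Y$ onto a neighborhood of $0\in\C^2$, a holomorphic map
$F\colon Y\to\C^N$ with $F^{-1}(0)=\pi^{-1}(0)$, and a plurisubharmonic
function $B\in C^2(\C^N)$, positively homogeneous of an even degree $D$, such
that
$$
a\circ\pi\ge B(F)+c|F|^D
$$
on $Y$ for some $c>0$.
\end{thm}

This is a statement about a single point. We need the normal coordinate to
vary regularly with the point, and we achieve this by making the data
semialgebraic. For the facts on semialgebraic sets that we use, see
\cite{BCR}.

\begin{lma}\label{select}
If $n=3$ and $\Omega$ is of finite type, then $M$ is a countable union of
uniformly supported sets $E$ with the following property. For $p\in E$ we
have $W_p(\zeta)=\omega_p(\zeta-p)$, where the $\omega_p$ are polynomials of
bounded degree, their coefficients are Lipschitz functions of $p$, and
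$d\omega_p(0)=2\partial\rho(p)$.
\end{lma}

\begin{proof}
For each standard model we fix, using the Weierstrass theorem on
$\{\sigma=1\}$, a continuous semialgebraic homogeneous function $\beta$ with
$B+2c\sigma\le\beta\le B+3c\sigma$.

Let $p\in M$ and translate it to the origin. In Theorem~\ref{edig} the map
$\pi$ is a branched covering, so $Z=F\circ\pi^{-1}(z)$ is a multivalued map
near $0\in\C^3$. Put $W=w$ and $m=(D,\ldots,D)$. After a small change of $B$
and a decrease of $c$ we get a standard model such that, near $0$ and for
all values of $Z$,
\begin{equation}\label{first}
\rho\ge\Re W+B(Z)+5c\sigma(Z)-\frac{\epsilon_0}4|W|,\qquad
|W|+\sigma(Z)\ge2|\zeta|^A .
\end{equation}
The second inequality holds for a large integer $A$ by the Nullstellensatz,
since $F^{-1}(0)=\pi^{-1}(0)$.

Let $T$ and $\omega$ be the Taylor polynomials of degree $A$ of $\rho$ and
$W$. By Artin's approximation theorem, \cite{Ar}, a holomorphic germ with
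values in an affine algebraic variety agrees to any given order with an
algebraic germ into the same variety. So there is an algebraic $d$-valued
germ $\hat Z$ that agrees with $Z$ to order $d(A+1)$. If $v$ is a value of
$\hat Z(\zeta)$, then the polynomial
$\prod_i\sum_j\lambda_j(v_j-Z^i_j(\zeta))$ in $\lambda$ has coefficients
$O(|\zeta|^{d(A+1)})$. Hence $|v-Z^i(\zeta)|=O(|\zeta|^{A+1})$ for some $i$.
By homogeneity and the second inequality in \eqref{first}, replacing
$\rho,W,Z^i$ by $T,\omega,v$ changes each term in \eqref{first} by
$o(|W|+\sigma(Z^i))$. Thus for some integer $j$,
\begin{equation}\label{second}
T\ge\Re\omega+\beta(\hat Z)-\frac{\epsilon_0}2|\omega|,\qquad
|\omega|+\sigma(\hat Z)\ge|\zeta|^A
\end{equation}
for $|\zeta|<1/j$ and all values of $\hat Z$. Moreover, $\hat Z$ is
holomorphic with semialgebraic graph over this ball, and
\begin{equation}\label{third}
\hat Z(0)=\{0,\ldots,0\},\quad\omega(0)=0,\quad d\omega(0)=2\partial T(0).
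\end{equation}

Conversely, let $T_p$ be the Taylor polynomial of degree $A$ of
$\rho(p+\cdot)$ at an arbitrary $p\in M$. If $(T_p,\omega,\hat Z)$ satisfies
\eqref{second} and \eqref{third}, then the Taylor remainder is at most
$C|\zeta|(|\omega|+\sigma(\hat Z))$. Hence the translates of $\omega$ and
$\hat Z$ form a support at $p$ with exponent $A$, and with a radius that
depends only on $\rho$, the model, $A$, and $j$.

Now fix the standard model, the integers $A,d,j$, and bounds for the number
and the degrees of the polynomials that describe the graph of $\hat Z$. There
are countably many such choices. By the Tarski--Seidenberg theorem, the pairs
$(T,\omega)$ for which such a $\hat Z$ exists, satisfying \eqref{second} and
\eqref{third}, form a semialgebraic set. On its projection $\mathcal T$ we
can choose $\omega$ as a semialgebraic function of $T$. This function is
$C^1$ on each of finitely many manifolds that cover $\mathcal T$, and so it
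is Lipschitz on each of countably many sets that cover $\mathcal T$. Since
$p\mapsto T_p$ is Lipschitz, the lemma follows if we take the preimages of
these sets and divide them into pieces of small diameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}]
A transverse curve is a countable union of compact arcs on each of which
$|\partial\rho(p)\cdot(q-p)|\ge c_0|q-p|$ for some $c_0>0$. Let $E$ be the
intersection of such an arc with one of the sets in Lemma~\ref{select}. For
$p,q\in E$ and $\zeta\in U(p,r)\cap U(q,r)$ we have
\begin{align*}
W_p(\zeta)-W_q(\zeta)
&=\omega_p(\zeta-p)-\omega_p(\zeta-q)+(\omega_p-\omega_q)(\zeta-q)\\
&=2\partial\rho(p)\cdot(q-p)+O(r|q-p|).
\end{align*}
After decreasing $r$, and dividing $E$ into finitely many pieces accordingly,
we get $|W_p-W_q|\ge c_0|q-p|$. Therefore $D_p(t)$ can meet $D_q(t)$ only if
$|q-p|\le2t/c_0$. Now Proposition~\ref{crit} applies with $\kappa=1$,
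$\Psi_{p,\delta}(\xi)=p+\delta\xi$, and $J$ a maximal $s\delta$-separated
subset of $E$.
\end{proof}

\section{Examples}

\begin{ex}\label{sharp}
Let $\Omega\subset\C^3$ be a real ellipsoid that is not biholomorphic to the
ball, see \cite{We}. A proper holomorphic map $\Omega\to\B_3$ would be an
unbranched covering by \cite{DF2}, and hence a biholomorphism. So $\B_4$
cannot be replaced by $\B_3$ in Theorem~\ref{main}.
\end{ex}

\begin{ex}
The curves in Theorem~\ref{curves} do occur. The domain
$$
|w|^2+|z_1^2-z_2^3|^2+|z_2|^8<1
$$
is pseudoconvex with smooth real analytic boundary. Along the transverse
circle $z=0$, $|w|=1$, the multitype is $(1,4,6)$ and the model polynomial is
$|z_1^2-z_2^3|^2$. It vanishes on the curve $t\mapsto(t^3,t^2)$, so by the
maximum principle it has no homogeneous plurisubharmonic minorant that is
strictly smaller outside the origin. Thus these points are not semiregular.
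\end{ex}

\begin{ex}
Every finite type point in $\C^2$ is semiregular. By Theorem~\ref{approx},
each smoothly bounded pseudoconvex domain of finite type in $\C^2$ therefore
maps properly into $\B_3$, without the real analyticity assumed in \cite{NS}.
In the same way, smoothly bounded convex domains of finite type in $\C^n$ map
properly into $\B_{n+1}$.
\end{ex}

\end{document}
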